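# Pathwise uniqueness below the exponent 3/4 for nonnegative solutions of the stochastic heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Signed solutions of $\partial_tX=\frac12\partial_x^2X+|X|^\gamma\dot W$ are pathwise unique exactly when $\gamma\ge3/4$. We show that nonnegative solutions have a strictly lower threshold: pathwise uniqueness, strong existence and comparison hold for $0.74\le\gamma<3/4$. We first prove that uniqueness follows if a rescaled boundary local time of the zero set vanishes. We then prove that it vanishes, using an explicit Lyapunov functional in Ornstein–Uhlenbeck variables.

## 1. Introduction

Let $W$ be space-time white noise on $\mathbb R_+\times\mathbb R$, let $0<\gamma<1$, and consider
$$\partial_tX=\tfrac12\partial_x^2X+X^\gamma\dot W,\qquad X\ge0. \tag{1}$$

### Previous results

- Mytnik and Perkins [MP] proved pathwise uniqueness for $\gamma>3/4$. Li, Xiong and Yang [LXY] recently proved it for $\gamma=3/4$. Both results allow signed solutions and general Hölder coefficients.
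- Mueller, Mytnik and Perkins [MMP1] showed that uniqueness among signed solutions fails for every $\gamma<3/4$. They list the nonnegative case as unsolved [MMP1, Example 1].
- Nonnegative solutions are unique in law for $\gamma=1/2$ (super-Brownian motion) and for $1/2<\gamma<1$ (Mytnik [M]).
- Pathwise uniqueness among nonnegative solutions fails for $\gamma\le1/2$ if immigration is added [BMP, C]. Li and Sun [LS] recently showed that it fails for (1) itself at $\gamma=1/2$.

To my knowledge, pathwise uniqueness for (1) was not known for any $\gamma<3/4$. It was therefore open whether $3/4$ is also the threshold for nonnegative solutions. We show that it is not.

### New results

Write $p_t$ for the heat kernel and $P_t$ for its semigroup. Let $C^+_{\rm tem}$ be the space of continuous $f\ge0$ with $\sup_x e^{-\lambda|x|}f(x)<\infty$ for all $\lambda>0$. A *solution* is a continuous adapted $C^+_{\rm tem}$-valued process, with deterministic initial value, such that
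$$X_t(x)=P_tX_0(x)+\int_0^t\!\!\int p_{t-s}(x-y)X_s(y)^\gamma\,W(ds,dy).$$
This is equivalent to the weak formulation, and solutions exist on some probability space [S]. Since $u^\gamma\le1+u$, the standard Burkholder and Gronwall argument gives
$$\sup_{t\le T}\sup_x e^{-\lambda|x|}\,\mathbb E X_t(x)^p<\infty\qquad(p,\lambda,T>0). \tag{2}$$

**Theorem 1.** *Let $0.74\le\gamma\le3/4$. If $X,Y$ are solutions of (1) on the same filtered space, driven by the same noise, then*
$$\mathbb E\,(X_t(x)-Y_t(x))^+\le P_t\big[(X_0-Y_0)^+\big](x)\qquad\text{for all }t,x. \tag{3}$$
*In particular, $X_0\le Y_0$ implies $X\le Y$ almost surely. For every $X_0\in C^+_{\rm tem}$, equation (1) has a pathwise unique strong solution.*

The constant $0.74$ is not optimized, and the range $1/2<\gamma<0.74$ remains open.

Put
$$b=\frac1{2(1-\gamma)}.$$
Over a time $\tau$, noise and diffusion balance at height $\tau^{b/2}$. We say that a solution satisfies **(V)** if there is $\delta>0$ such that, for every $T$,
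$$\sup_x\int_0^1\frac{d\tau}{\tau^2}\int_0^T\mathbb E\big[P_\tau X_t(x);\ P_\tau X_t(x)\le\tau^{b/2-\delta}\big]\,dt<\infty. \tag{V}$$

**Theorem 2.** *Let $1/2\le\gamma<1$. Two solutions driven by the same noise that both satisfy (V) satisfy (3).*

**Theorem 3.** *If $0.74\le\gamma\le3/4$, every solution satisfies (V), with $\delta=10^{-4}$.*

These two theorems give (3), and hence comparison and pathwise uniqueness. Strong existence then follows from the Yamada–Watanabe theorem [K]. This proves Theorem 1.

### Origin of the method

For $\gamma=1/2$, Hughes [H] measures the boundary of the zero set by the rescaled mass at small positive heights. He shows that $\lambda^{2\lambda_0}X_te^{-\lambda X_t}\,dx$ converges, as $\lambda\to\infty$, to a nontrivial *boundary local time*. Here $\lambda_0\in(1/2,1)$ is the killed Ornstein–Uhlenbeck eigenvalue of [MMP2]. His proof follows two ancestral lines in similarity variables, where they become Ornstein–Uhlenbeck processes.

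Condition (V) makes the analogous quantity with normalization $\lambda^{4(1-\gamma)}$ vanish (Corollary 10). At $\gamma=1/2$ that quantity blows up because $\lambda_0<1$, which is consistent with [LS].

To prove (V) we use the same similarity variables and a two-line functional. For $\gamma>1/2$ there is no deterministic log-Laplace equation, so we replace the eigenfunction by an explicit Lyapunov functional.

The heuristic that solutions can separate only at the boundary of the zero set is from [MMP2]. The paper [HP] mentions an unpublished conditional result of Mytnik and Perkins in this direction for $\gamma=1/2$. As in [LXY], Section 2 uses time steps of length $\tau$ and truncates the Lipschitz constant near $\tau^{-1/4}$.

## 2. Proof of Theorem 2

Put $D=X-Y$ and $S=X+Y$.

### 2.1 A short-time estimate

For $g\ge0$ define
$$\mathcal Kg(r,x)=\int_0^r\!\!\int p_{r-r'}(x-y)^2g(r',y)\,dy\,dr'.$$
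Since $p_r^2=(4\pi r)^{-1/2}p_{r/2}$,
$$\int_0^r\!\!\int p_{r-r'}(x-y)^2\,p_{r'}(y-x')^2\,dy\,dr'=\tfrac12\sqrt{\pi r}\;p_r(x-x')^2 .$$
Fubini's theorem and Minkowski's inequality give, respectively,
$$\mathcal K^2g\le\sqrt r\,\mathcal Kg,\qquad \mathcal K\big[(P_\cdot f)^2\big]\le\sqrt r\,(P_rf)^2\quad(f\ge0). \tag{4}$$

**Lemma 4.** *Let $U$ be $X$, $Y$ or $D$, and let $\Sigma$ be its noise coefficient. Suppose $|\Sigma|\le K|U|+R$, where $K$ is constant and $R\ge0$ is a bounded predictable field. Fix $s\ge0$ and $p\ge2$. Write $\|\cdot\|$ for the conditional $L^p$ norm given $\mathcal F_s$, and put $N_r=U_{s+r}-P_rU_s$. There is $C_p$ such that, whenever $C_pK^2\sqrt r\le1$,*
$$\|N_r(x)\|^2\le C_pK^2\sqrt r\,\big(P_r|U_s|(x)\big)^2+C_p\,\mathcal K\big[\|R_{s+\cdot}\|^2\big](r,x).$$

*Proof.* Put $g=\|N\|^2$ and $g_0=K^2(P_\cdot|U_s|)^2+\|R_{s+\cdot}\|^2$. The conditional Burkholder and Minkowski inequalities give
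$$g\le c_p(\mathcal Kg_0+K^2\mathcal Kg).$$
Apply $\mathcal K$ and use (4) to get $\mathcal Kg\le c_p\sqrt r\,(\mathcal Kg_0+K^2\mathcal Kg)$. By (2), $\mathcal Kg<\infty$ almost surely. So if $2c_pK^2\sqrt r\le1$, then $K^2\mathcal Kg\le\mathcal Kg_0$, and hence $g\le2c_p\mathcal Kg_0$. Now use (4) again. ∎

### 2.2 A large average keeps the solution away from zero

Let $\delta$ work in (V) for both solutions. Fix $T$, and fix $\eta\in(0,1/8)$ with $4b\eta<\delta$. For small $\tau$ put
$$h=\tau^{1-4\eta},\qquad \varepsilon=\tau^{b/2-4b\eta},\qquad K=2\varepsilon^{\gamma-1}.$$
Then $K^2\sqrt h=4\tau^{2\eta}$.

Call a quantity *negligible* if, for every $j$, it is at most $C_j\tau^je^{|x|}$ for small $\tau$, uniformly in $s\in[h,T]$ and $x\in\mathbb R$. Define
$$\mathcal G=\{P_\tau S_s(x)>15\varepsilon\}\in\mathcal F_s .$$

**Lemma 5.** *The probability $\mathbb P(\mathcal G,\ S_{s+r}(y)\le\varepsilon)$ is negligible, uniformly in $0\le r\le\tau$ and $|y-x|\le\tau^{1/2-\eta}$.*

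*Proof.* Put $f=S_{s-h}$, $\alpha=P_{h+\tau}f(x)$ and $\beta=P_{h+r}f(y)$. Since $u^\gamma\le Ku+K\varepsilon$, Lemma 4 applies to $X$ and $Y$ from time $s-h$, with $R=K\varepsilon$. It gives
$$\|S_{s-h+r'}(y')-P_{r'}f(y')\|\le C_p\tau^\eta\big(P_{r'}f(y')+\varepsilon\big)\qquad(r'\le2h,\ y'\in\mathbb R).$$
By Minkowski's inequality, also $\|P_\tau S_s(x)-\alpha\|\le C_p\tau^\eta(\alpha+\varepsilon)$. As $p$ is arbitrary, outside an event of negligible probability
$$P_\tau S_s(x)\le2\alpha+\varepsilon,\qquad S_{s+r}(y)\ge(\beta-\varepsilon)/2. \tag{5}$$

Next we compare $\alpha$ and $\beta$. Let $d=\tau^{1/2-5\eta/2}$. For $|y'-x|\le d$,
$$\log\frac{p_{h+\tau}(x-y')}{p_{h+r}(y-y')}\le\frac{2d\tau^{1/2-\eta}+\tau^{1-2\eta}}{2h}+\frac{d^2\tau}{2h^2}=O(\tau^{\eta/2}).$$
Since $d^2/h=\tau^{-\eta}$, the contribution of $|y'-x|>d$ to $\alpha$ has negligible expectation, by (2). Hence $\alpha\le2\beta+\varepsilon$ outside an event of negligible probability.

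When this bound and (5) hold, $S_{s+r}(y)\le\varepsilon$ implies successively $\beta\le3\varepsilon$, $\alpha\le7\varepsilon$ and $P_\tau S_s(x)\le15\varepsilon$. ∎

### 2.3 One time step

Put $u_s(x)=\mathbb E|D_s(x)|$ and $e_\tau(s,x)=\mathbb E[P_\tau S_s(x);\mathcal G^c]$.

**Lemma 6.** *We have $u_{s+\tau}(x)\le P_\tau u_s(x)+e_\tau(s,x)+\text{a negligible term}$.*

*Proof.* Since $|D|\le S$, we have $\mathbb E[|D_{s+\tau}(x)|;\mathcal G^c]\le e_\tau(s,x)$.

To treat $\mathcal G$, put $A=P_\tau|D_s|(x)$ and $N=D_{s+\tau}(x)-P_\tau D_s(x)$. The function $c\mapsto\mathbb E(|c+N|\mid\mathcal F_s)$ is convex, so its maximum over $[-A,A]$ is attained at an endpoint. Since $N$ has conditional mean zero,
$$\mathbb E\big(|D_{s+\tau}(x)|\mid\mathcal F_s\big)\le A+2\,\mathbb E\big((|N|-A)^+\mid\mathcal F_s\big). \tag{6}$$

From $|X^\gamma-Y^\gamma|\le\max(X,Y)^{\gamma-1}|D|$ we get
$$|X^\gamma-Y^\gamma|\le K|D|+R,\qquad R=\mathbf 1\{S\le\varepsilon\}.$$
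Let $V^2=\mathcal K[\|R_{s+\cdot}\|^2](\tau,x)$ and $A'=A+\tau^{-\eta}V$. Lemma 4 gives $\|N\|\le C_p\tau^\eta A'$. If $A'=0$, then $N=0$. Otherwise $(|N|-A')^+\le|N|^p/(A')^{p-1}$. In either case
$$\mathbb E\big((|N|-A)^+\mid\mathcal F_s\big)\le\tau^{-\eta}V+(C_p\tau^\eta)^pA'. \tag{7}$$

By Jensen's inequality,
$$\mathbb E[V^2;\mathcal G]\le\int_0^\tau\!\!\int p_{\tau-r}(x-y)^2\,\mathbb P(\mathcal G,\ S_{s+r}(y)\le\varepsilon)^{2/p}\,dy\,dr .$$
This is negligible for each $p$: use Lemma 5 for $|y-x|\le\tau^{1/2-\eta}$ and the Gaussian tail elsewhere. Also $\mathbb EA=P_\tau u_s(x)\le Ce^{|x|}$. Integrate (6) and (7) over $\mathcal G$ and take $p$ arbitrarily large. ∎

### 2.4 Conclusion

For small $\tau$ we have $15\varepsilon\le\tau^{b/2-\delta}$. Then $e_\tau$ is at most the sum of the expectations in (V) for $X$ and for $Y$. Fix $x_0$ and $0<t<T$. Since $\int_0^1d\tau/\tau=\infty$, condition (V) gives a sequence $\tau\downarrow0$ along which
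$$E(\tau):=\frac1\tau\int p_T(x_0-x)\int_0^Te_\tau(s,x)\,ds\,dx\longrightarrow0.$$

Let $J(s)=P_{T-s}u_s(x_0)$, which is continuous by (2). Apply $P_{T-s-\tau}$ to Lemma 6 and integrate over $s\in[h,t]$. For these $s$ and small $\tau$ we have $p_{T-s-\tau}\le Cp_T$, so
$$\frac1\tau\int_t^{t+\tau}J\le\frac1\tau\int_h^{h+\tau}J+CE(\tau)+o(1).$$
Hence $J(t)\le J(0)$. Letting $T\downarrow t$ gives $\mathbb E|D_t(x_0)|\le P_t|D_0|(x_0)$. Adding the identity $\mathbb ED_t(x_0)=P_tD_0(x_0)$ gives (3). ∎

## 3. Proof of Theorem 3

Put $q=2\gamma=2-1/b$. Throughout this section $1.48\le q\le1.5$ and $1.92\le b\le2$.

### 3.1 Similarity variables

Fix $x$, and let $m=p_1$. For $t\ge0$ and $\tau>0$ define
$$\mu(y)=8^b\tau^{-b/2}X_t(x+\sqrt\tau\,y)\,m(y),\qquad z=\int\mu=8^b\tau^{-b/2}P_\tau X_t(x).$$
We have $z=0$ exactly when $X_t\equiv0$. This state is absorbing, because $t\mapsto P_{\theta-t}X_t(x)$ is a nonnegative martingale for each $\theta$.

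When $z>0$, let $\rho=\mu/z$. This is a probability density, which plays the role of the law of one ancestral line. Set
$$n=8z^{-1/b}\rho^qm^{2-q},\qquad v=\int n,\qquad M=\int y^2\rho,\qquad \Lambda=\int\rho^2 .$$
To describe two lines, set
$$k(r)=\big((1-|r|)^+\big)^2,\qquad \varphi=k*\rho,\qquad Q=\int\varphi\rho .$$
Both $\varphi$ and $Q$ take values in $[0,1]$.

The quantity $v$ will be the relative variance rate of $z$. The next lemma says that, for given $z$, it is small only if $M$ is large, and large only if $\Lambda$ is large.

**Lemma 7.** *For every $B\in L^2(\rho)$,*
$$\int\rho^qm^{2-q}\ge\frac{5.9-M}{27}, \tag{8}$$
$$\int B\rho^qm^{2-q}-8\Lambda\le\frac1{80}\int B^2\rho+\frac1{10}. \tag{9}$$

*Proof.* By Jensen's inequality,
$$\log\int\rho^qm^{2-q}\ge(q-1)\int\rho\log\rho+(2-q)\int\rho\log m .$$
Nonnegativity of relative entropy gives $\int\rho\log\rho\ge\int\rho\log p_3$. Therefore
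$$\int\rho^qm^{2-q}\ge(2\pi)^{-1/2}\,3^{-(q-1)/2}\exp\Big(-\Big(\frac{q-1}6+\frac{2-q}2\Big)M\Big)\ge0.303\,e^{-0.34M}.$$
The tangent to the last function at $M=3$ is $0.303e^{-1.02}(2.02-0.34M)$. Since $0.303\cdot0.34\,e^{-1.02}>1/27$ and $2.02/0.34>5.9$, this proves (8) for $M\le5.9$. For larger $M$, (8) is trivial.

For (9), put $c^2=\int B^2\rho$ and $r^2=5\Lambda/2$. Cauchy–Schwarz, the bound $m\le2/5$, and Jensen's inequality (note $2q-2\le1$) give
$$\int B\rho^qm^{2-q}\le c\,(2/5)^{2-q}\Lambda^{q-1}.$$
So the left side of (9) is at most $\frac25(cr^{2q-2}-8r^2)$.

If $r\ge1$, this is at most $\frac25(cr-8r^2)\le c^2/80$. If $r\le1$, then $r^{2q-2}\le r^{0.96}\le0.96r+0.04$, which gives the bound
$$\frac{(0.96c)^2}{80}+0.016c=\frac{c^2}{80}+0.016c-0.00098c^2\le\frac{c^2}{80}+\frac1{10}.\qquad∎$$

### 3.2 The test functions

A dot denotes $z\,d/dz$, so that $z^2F''=\ddot F-\dot F$. With $\xi=\sqrt z$, define:

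| range | $F$ | $H$ | $\chi$ |
|---|---|---|---|
| $0\le z\le1$ | $63\xi-61\xi^2+19\xi^3$ | $1/57$ | $\xi(1-\xi)(13.5-11.5\xi)$ |
| $1\le z\le3$ | $22-z$ | $1/57$ | $0$ |
| $z\ge3$ | $361/(z+16)$ | $361/\big(3(z+16)^3\big)$ | $0$ |

On $(0,\infty)$, $F$ is $C^1$ and piecewise smooth. The functions $H$ and $\chi$ are continuous and nonnegative. The only jump of $H'$ is a downward jump at $z=3$. Put
$$G=z^2H,\qquad \Psi=F(z)+G(z)Q,$$
with $\Psi=0$ when $z=0$. The function $F$ is bounded, and
$$\min(z,1/z)\le F\le\Psi\le2F,\qquad \dot F\le F. \tag{10}$$
For $0<z<1$,
$$\ddot F-\dot F=-15.75\xi+14.25\xi^3<0,\qquad \dot\chi-\chi=-6.75\xi+5.75\xi^3<0. \tag{11}$$

Define
$$\mathcal L_1=\chi\,(M-1)+(\dot\chi-\chi)\,v,$$
$$\mathcal L_2=b\dot F+b\dot G\,Q+G\big(\tfrac92-8\Lambda\big)+\int Bn,$$
where
$$B(y)=\ddot F-\dot F+2G+z^4H''Q+4z^3H'\varphi(y).$$

### 3.3 Itô's formula in two directions

We apply Itô's formula along the lines $\tau=\text{const}$ and along the lines $t+\tau=\text{const}$. The first family controls $M$ on average. In the second, the two-line term $GQ$ controls $\Lambda$.

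For $\kappa,\epsilon\in(0,1)$ write
$$\langle Z\rangle=\int_\epsilon^1\tau^{-1-\kappa}\int_0^T\mathbb E[Z;\ z>0]\,dt\,d\tau .$$

**Lemma 8.** *The following averages converge absolutely and satisfy*
$$|\langle\mathcal L_1\rangle|\le C,\qquad \langle2\kappa\Psi+\mathcal L_2\rangle\ge-C,$$
*where $C$ depends only on $\kappa$ and $T$.*

*Proof.* **Step 1: $\tau$ fixed.** By the weak form of (1), $z$ is a continuous semimartingale in $t$ with drift $z(M-1)/(2\tau)$. Since $bq/2=b-\frac12$, its quadratic variation rate is
$$8^{2b}\tau^{-b-1/2}\int X_t(x+\sqrt\tau\,y)^q\,m(y)^2\,dy=z^2v/\tau .$$
Let $f(z)=\int_0^z\chi(u)\,du/u$, a bounded function. By Itô's formula, $f(z)$ has drift $\mathcal L_1/(2\tau)$ while $z>0$.

**Step 2: $t+\tau$ fixed.** Let $\mathcal Ag=\frac12g''-\frac y2g'$ be the Ornstein–Uhlenbeck generator. As $\partial_t=-\partial_\tau$ here,
$$\big(\partial_t+\tfrac12\partial_r^2\big)\big[p_\tau(r)\,g(r/\sqrt\tau)\big]=\tau^{-1}p_\tau(r)\,(\mathcal Ag)(r/\sqrt\tau).$$
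Hence, for $g\in C_b^2$, the process $\int g\mu$ has drift $\tau^{-1}\int(\mathcal Ag+\frac b2g)\mu$. The covariation rate of $\int g_1\mu$ and $\int g_2\mu$ is $\tau^{-1}z^2\int g_1g_2n$.

Now consider $z^2Q=\iint k(y-y')\mu(y)\mu(y')\,dy\,dy'$. With $r=y-y'$,
$$(\mathcal A_y+\mathcal A_{y'})\,k(y-y')=k''(r)-\tfrac r2k'(r)=-4\delta_0(r)+\big(2+|r|(1-|r|)\big)\mathbf 1_{|r|<1}\le-4\delta_0(r)+\tfrac94 .$$
It follows that $z^2Q$ has drift at most
$$\tau^{-1}z^2\big(bQ-4\Lambda+\tfrac94+v\big),$$
and that its covariation rate with $z$ is $2\tau^{-1}z^3\int\varphi n$.

To justify this, first mollify $k$, write the quadratic form as a Fourier integral of $|\int e^{i\omega y}\mu(y)\,dy|^2$, and use the product rule. Then remove the mollification, using (2) and the continuity of $\mu$.

Apply the Itô–Tanaka formula to $\Psi=F(z)+H(z)\,z^2Q$. The local time term at $z=3$ is nonpositive. Since $v>0$, the process $z$ spends zero time in $\{1,3\}$. So while $z>0$, the finite variation part of $d(\tau^{-\kappa}\Psi)$ is at most
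$$\tfrac12\tau^{-1-\kappa}(2\kappa\Psi+\mathcal L_2)\,dt .$$

**Step 3: expectations.** We have $G+|z^3H'|+|z^4H''|\le C\min(z^2,1)$ and $\chi M\le C(\int y^4\mu)^{1/2}$. By (2), every term of $\mathcal L_1$ and $\mathcal L_2$ is therefore bounded in $L^1(\mathbb P)$ on $[0,T]\times[\epsilon,1]$, with two possible exceptions. These are $(\dot\chi-\chi)v$ and $(\ddot F-\dot F)v$ on $\{z<1\}$, and both are nonpositive by (11).

On each line, the processes $f(z)$ and $\tau^{-\kappa}\Psi$ are bounded and continuous, and they vanish after extinction. Localize by stopping times increasing to the extinction time. Monotone convergence shows that the two exceptional terms are integrable, uniformly over the lines. We may then remove the localization.

Step 1 gives $|\int_0^T\mathbb E[\mathcal L_1;z>0]\,dt|\le2\tau\|f\|_\infty$. Since $\kappa<1$, this proves the first bound.

The lines of Step 2 enter the rectangle $[0,T]\times[\epsilon,1]$ through $\{\tau=1\}$ or $\{t=0\}$. Integrate over these lines and discard the nonnegative exit values. This gives
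$$\langle2\kappa\Psi+\mathcal L_2\rangle\ge-4\|F\|_\infty\Big(T+\int_0^1\tau^{-\kappa}d\tau\Big).\qquad∎$$

### 3.4 The pointwise inequality

**Lemma 9.** *For $z>0$ with $z\notin\{1,3\}$,*
$$\mathcal E:=(2-b)\Psi+\mathcal L_2-\mathcal L_1\le-F/700 .$$

*Proof.* Since $\dot F\le F$ and $b\ge1.92$,
$$(2-b)F+b\dot F\le0.08F+1.92\dot F .$$
For $z<3$ we have $G=z^2/57$. In that range
$$\big((2-b)G+b\dot G\big)Q\le4G,\qquad B=\ddot F-\dot F+2G .$$

**Case $z<1$.** Here $z^{-1/b}\ge1/\xi$, so (8) gives $M-1\ge4.9-\frac{27}8\xi v$. Dropping the term $-8G\Lambda$,
$$\mathcal E\le\big[0.08F+1.92\dot F+8.5G-4.9\chi\big]+\big[\ddot F-\dot F+\chi-\dot\chi+2G+\tfrac{27}8\xi\chi\big]\,v .$$
For the first bracket,
$$0.08F+1.92\dot F=65.52\xi-122\xi^2+56.24\xi^3,$$
$$4.9\chi=66.15\xi-122.5\xi^2+56.35\xi^3,\qquad 8.5G\le0.15\xi^3 .$$
So the first bracket is at most
$$\xi(-0.63+0.5\xi+0.04\xi^2)\le-0.09\xi\le-F/700,$$
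because $F\le63\xi$.

By (11) and $2G\le\xi^3/2$, the second bracket is at most
$$-9\xi(1-\xi^2)+\tfrac{27}8\xi\chi=-\tfrac9{16}\,\xi(1-\xi)\,(16-65\xi+69\xi^2).$$
This is nonpositive, since $65^2<4\cdot16\cdot69$.

**A bound for $z>1$.** Now $z^{-1/b}\le z^{-1/2}$. Applying (9) to the function $8z^{-1/b}B/G$ gives
$$G\big(\tfrac92-8\Lambda\big)+\int Bn\le G\Big(4.6+\frac{0.8}z\int(B/G)^2\rho\Big). \tag{12}$$
Also $\mathcal L_1=0$ in this range.

**Case $1<z<3$.** Here $B=2G$. By (12),
$$\mathcal E\le1.76-2z+\frac{8.6z^2+3.2z}{57}.$$
The right side is convex and is below $-0.03$ at both $z=1$ and $z=3$. Since $F\le21$, we get $\mathcal E\le-F/700$.

**Case $z>3$.** Put $a=z/(z+16)\in(0.15,1)$. Then
$$\dot F=-aF,\qquad G=a^2F/3,\qquad \ddot F-\dot F=6G,$$
$$z^3H'=-3aG,\qquad z^4H''=12a^2G,$$
$$(2-b)G+b\dot G=(2+b-3ab)\,G\le(4-5.76a)\,G .$$
Consequently
$$B/G=8-12a(1-a)Q-12a(\varphi-Q).$$
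Under $\rho$, the mean of this function lies in $[5,8]$. Its variance is at most $36a^2$, because $0\le\varphi\le1$. So $\int(B/G)^2\rho\le64+36a^2$.

Use (12), the identity $1/z=(1-a)/(16a)$, and the inequality $(1-a)(64+36a^2)\le64-55a$. We obtain
$$\frac{\mathcal E}{aF}\le-1.92+g(a),\qquad g(a)=\frac{0.08}a+\frac a3\big(4.6+(4-5.76a)^+\big)+\frac{64-55a}{60}.$$

For $0.15\le a\le2/3$, convexity gives $0.08/a\le0.654-0.8a$. Hence
$$g(a)\le1.721+1.15a-1.92a^2\le1.721+\frac{1.15^2}{7.68}<1.9 .$$
For $2/3\le a\le1$, we have $(4-5.76a)^+\le0.16$. Hence
$$g(a)\le1.187+0.67a<1.9 .$$
Therefore $\mathcal E\le-0.02aF\le-F/700$. ∎

### 3.5 Conclusion

Take $\delta=10^{-4}$ and $\kappa=1-b/2+2\delta\in(0,1)$. By Lemma 9 and (10),
$$2\kappa\Psi+\mathcal L_2-\mathcal L_1=\mathcal E+4\delta\Psi\le-\big(\tfrac1{700}-8\delta\big)F .$$
Since $8\delta<1/700$, Lemma 8 gives $\langle F\rangle\le C$, uniformly in $\epsilon$ and $x$.

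If $P_\tau X_t(x)\le\tau^{b/2-\delta}$, then $z\le8^b\tau^{-\delta}$. In that case (10) gives $z\le8^{2b}\tau^{-2\delta}F(z)$. Thus
$$\tau^{-2}\,P_\tau X_t(x)\,\mathbf 1\{P_\tau X_t(x)\le\tau^{b/2-\delta}\}\le8^b\,\tau^{-1-\kappa}F(z).$$
Integrating and letting $\epsilon\downarrow0$ proves (V). ∎

## 4. Vanishing of the boundary local time

**Corollary 10.** *Let $0.74\le\gamma\le3/4$, $0<t_0<T$ and $x\in\mathbb R$. Every solution satisfies*
$$\mathbb E\int_{t_0}^TX_t(x)^{4\gamma-3}\,\mathbf 1\{X_t(x)>0\}\,dt<\infty$$
*and*
$$\lim_{\lambda\to\infty}\lambda^{4(1-\gamma)}\,\mathbb E\int_{t_0}^TX_t(x)\,e^{-\lambda X_t(x)}\,dt=0 .$$

*Proof.* Apply Lemma 5 with $Y=0$, $r=\tau$ and $y=x$. Since $\tau^{b/2}\le\varepsilon$,
$$\mathbb E\big[X_{s+\tau}(x);\ X_{s+\tau}(x)\le\tau^{b/2}\big]\le e_\tau(s,x)+\text{a negligible term}.$$
Integrate against $\tau^{-2}\,ds\,d\tau$ over small $\tau$ and use (V). Since $1-2/b=4\gamma-3$, this gives the first claim. The second follows by dominated convergence, because $\lambda^{2/b}ue^{-\lambda u}\le Cu^{1-2/b}$ for $u>0$. ∎
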